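# The K(π,1) problem for double affine Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that complements of elliptic root arrangements are aspherical in every Lie type. Consequently, double affine Artin groups are torsion-free, and the discriminant complements of the simple elliptic hypersurface singularities are aspherical. The proof uses the symmetry between real and imaginary parts that underlies Ion's construction of the duality involution of double affine Hecke algebras.

## 1. Introduction

Let $R$ be an irreducible reduced root system of linear forms on a real vector space $V$. Let $r\in\{1,2,3\}$ be the ratio of its squared root lengths. Choose lattices $L_{\rm long}\subset L_{\rm short}\subset\mathbb C$ of index $1$ or $r$, and write $L_\alpha$ for the lattice attached to the length of $\alpha$. Put
$$Y=\{z\in V\otimes\mathbb C:\ \alpha(z)\notin L_\alpha\text{ for all }\alpha\in R\}.$$

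**Theorem 1.** The space $Y$ is aspherical.

**Corollary 2.**

(a) For every irreducible affine type other than $A_{2n}^{(2)}$, the regular orbit space of the double affine Weyl group is a $K(\pi,1)$ for the double affine Artin group. This group is therefore torsion-free and has finite cohomological dimension.

(b) The discriminant complements of the simple elliptic singularities $\tilde E_6,\tilde E_7,\tilde E_8$ are aspherical.

*Proof.* The orbit space of [I, §3.1] is covered by $Y\times\mathbb C^*$, and its fundamental group is the double affine Artin group [I, Theorem 3.3; vdL]. By Looijenga [L], each complement in (b) has a covering space homotopy equivalent to $Y\times\mathbb C^*$, with $R$ of type $E_6$, $E_7$ or $E_8$; see the proof of [A, Theorem 8.1]. ∎

The proof also gives a result on the category that it uses.

**Theorem 3.** Let $C$ be a fibre of affine ADE type in a relatively minimal projective elliptic surface with a section. The principal component $\mathrm{Stab}^\circ$ of the space of normalized stability conditions on complexes supported on $C$ (§4) is contractible.

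### Previous results

Asphericity for finite reflection arrangements is due to Deligne [D], and for affine ones to Paolini and Salvetti [PS]. A 2026 preprint of OpenAI [O] proves the $K(\pi,1)$ conjecture for all Artin groups. These results concern complexified real arrangements and do not cover $Y$.

Elliptic arrangements that admit Fadell–Neuwirth fibrations, such as those of type $A$, are aspherical; see [BD]. Allcock [A, Corollary 7.2 and Theorem 8.1] showed that Theorem 1 and Corollary 2(b) would follow from a CAT(0) conjecture. That conjecture is open even for braid arrangements [PP], and we neither use nor prove it. To my knowledge, Theorem 1 was open in particular for $F_4,E_6,E_7,E_8$.

In the opposite direction, Saito [S] has suggested that elliptic regular orbit spaces have nontrivial higher homotopy, and has developed a construction of candidate classes in $\pi_2$. Theorem 1 rules this out for the arrangements above. For covering theorems and simple connectedness conjectures related to Theorem 3, see [R, STW].

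### Method

Ion [I] obtains Cherednik's involution by exchanging the real and imaginary parts of $Y$. We use this exchange to iterate a deformation.

Points of the universal cover $X$ of $Y$ define stability conditions. For an object $G$, let $X_b\subset X$ be the locus where its largest phase is less than $b$. We use Morse theory in the imaginary part to push spheres from $X_1$ into $X_{1/2}$. The local input for this step comes from Morse theory in the real part. Exchanging the two parts gives the step from $X_{3/2}$ to $X_1$. Alternating the two steps pushes any sphere into a contractible set.

Several ingredients have precedents:

- Extreme cohomological degrees are used in [BT], and extreme phases in [BB].
- The preprint [O] uses top-degree multiplicities as heights, together with convexity of dimension vectors of subobjects.
- Our convex functions are support functions of Harder–Narasimhan polytopes, as in [BKT].
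- The Morse theory is that of [BeB], applied to complexes of the kind introduced in [CD].

## 2. Reduction to simply laced root systems

Let $\tilde R\subset\mathfrak h$ be an ADE root system, with roots of square $2$. On $\Lambda=\mathbb Z\tilde R\oplus\mathbb Z^2$ put
$$\chi((a,m,n),(a',m',n'))=(a,a').$$
Call $v=(a,m,n)$ a *root* if $a\in\tilde R$. A point $p\in\mathfrak h$ gives two functionals,
$$x_p(v)=(a,p)+m,\qquad y_p(v)=(a,p)+n,$$
and a vector $\eta$ gives $\eta(v)=(a,\eta)$. The *mirrors* in $\mathfrak h$ are the hyperplanes $(\alpha,p)=k$, with $\alpha\in\tilde R$ and $k\in\mathbb Z$.

Let $\gamma$ be an isometry preserving the set of mirrors. Let $E$ be its fixed space, with direction $V$. Assume that $E$ lies in no mirror, and that distinct mirrors with the same nonempty trace on $E$ are perpendicular. Put $E_x=\{x_p:p\in E\}$, $E_y=\{y_p:p\in E\}$, and
$$Y=\{(x,y)\in E_x\times E_y:\ x(v)+iy(v)\ne0\text{ for all roots }v\}.$$

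Up to a real linear change of $\mathbb C$, every space in Theorem 1 has this form. For index one, take $\gamma=1$ in the ADE cases. For $B_n,C_n,F_4,G_2$, take the diagram automorphism of $D_{n+1},A_{2n-1},E_6,D_4$, respectively. For index $r>1$, use the following.

- For $B_n$, take $\tilde R=D_{n+2}$ and $\gamma(p)=(1-p_1,p_2,\dots,p_{n+1},-p_{n+2})$. Type $C_n$ with index two gives the same arrangement.
- For $F_4$, take $E_7\supset D_4\times A_1^3$ and $E=\frac14(\beta_1+\beta_2+\beta_3)+\mathbb RD_4$, where the $\beta_j$ are roots of the three $A_1$ factors. Let $\gamma$ be $-1$ normal to $E$.
- For $G_2$, take $E_6\supset A_2^3$ and $E=\frac13(\theta_2+\theta_3)+\mathbb RA_2$, where $\theta_2,\theta_3$ are the highest roots of the last two factors. Let $\gamma$ rotate each normal plane by a third of a turn, with the senses chosen so that its translation part is a coweight.

In these three cases the branching rules give $L_{\rm long}=\mathbb Z[i]$ and $L_{\rm short}=\mathbb Z[i]+\mathbb Z\frac{1+i}r$. Each trace comes from one mirror or from $r$ perpendicular mirrors.

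We need two properties. Both are symmetric in $x$ and $y$.

**(F1)** The chambers of $E_y$ are simplices. Each is the fixed set of a $\gamma$-stable alcove, and its walls correspond to the orbits of the simple affine roots of that alcove.

**(F2)** For $y_0\in E_y$, the roots killed by $y_0$ form a $\gamma$-stable union $R_0$ of affine root systems. Their walls in $E_x$ form an affine reflection arrangement. The walls of a chamber correspond to the $\gamma$-orbits of the simple roots of $R_0$. Each orbit consists of orthogonal roots, and the product of their reflections restricts to the reflection in the wall.

These are the usual facts about folding. For orthogonality, note that the roots in an orbit have the same nonconstant restriction to $E_x$.

## 3. Topological tools

A *partial equivalence* is a weak homotopy equivalence onto a union of path components. We use the nerve lemma, the carrier lemma, and the following two facts.

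**(T1)** Suppose a semiflow preserves an open subset and every point eventually enters that subset. Then its inclusion is a weak equivalence.

**(T2)** A map is a weak equivalence if it is one over each member of a basis-like open cover [M, Theorem 6]. Basis-like means that the intersection of any two members is a union of members.

### 3.1. Windows

Take a finite or affine reflection arrangement, possibly reducible or nonessential, in a Euclidean space $E$ with direction $V$. Let $W$, $A$ and $A^+$ be its Coxeter group, Artin group and Artin monoid. The monoid embeds in $A$ [P1].

Reduced words embed $W$ as a subset of $A^+$, whose elements are called *simple*. Write $u\le v$ if $u^{-1}v\in A^+$. A *last letter* of a positive element is a generator that divides it on the right. The last letters form a set $T$ with $W_T$ finite, and the longest element $\Delta_T$ of $W_T$ is also a right divisor [BS].

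Let
$$\mathcal M=\{(a,\eta)\in E\times V:\text{ no wall contains }a\text{ and is parallel to }\eta\}.$$
Its universal cover $\widetilde{\mathcal M}$ is contractible [D, PS]. We recall its standard description; see [P2].

The lifts of the sets (chamber)$\times V$ are indexed by $u\in A$. We call them *windows*, and write $\bar u$ for the underlying chamber. Moving $a$ across the wall of type $s$, to the side toward which $\eta$ points, leads from $u$ to $us$. The *source* of a point $(a,\eta)$ is the window containing $(a-\varepsilon\eta,\eta)$ for small $\varepsilon>0$.

The universal Salvetti complex has a polytopal cell $c=(u,T)$ whenever $W_T$ is finite. Its vertices are the $uz$ with $z\in W_T$, and its *top* is $u\Delta_T$. For $P\subset A$, let $\operatorname{Sal}(P)$ be the union of the cells with all vertices in $P$.

The cell $c$ determines a face $F$ of the arrangement, and a chamber $V_c\subset V$ of the linear arrangement of walls through $F$. Let $\omega(F)$ be the open barycentric star of $F$, and let $O_c$ be the corresponding lift of $\omega(F)\times V_c$. Sets $O_c$ intersect exactly when their cells form a chain. The intersection is then a contractible set times the smallest of the cones.

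Call $U\subset A$ an *upper set* if $UA^+\subset U$. The points with source in such a $U$ form the open set
$$O(U)=\bigcup_{c\subset\operatorname{Sal}(U)}O_c\ \simeq\ \operatorname{Sal}(U).$$

We record two contractibility statements.

**(T3)** If $P\subset wA^+$ is nonempty and downward closed in $wA^+$, then $\operatorname{Sal}(P)$ is contractible.

Add the vertices $b$ in order of length. The cells with top $b\neq w$ are the faces containing $b$ of a single polytope, whose type is the set of last letters of $w^{-1}b$. This polytope is attached along its faces that miss $b$, and these form a contractible complex.

**(T4)** If $W$ is finite and $U$ is a nonempty upper set, then $\operatorname{Sal}(U)$ is contractible.

The rotation $\dot a=\eta$, $\dot\eta=-a$ increases sources, and multiplies them by the longest element $\Delta$ in time $\pi$. For every $u$, we have $u\Delta^k\in U$ for large $k$. Apply (T1).

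### 3.2. Systems of convex functions

Let $U$ be a nonempty upper set. A *descent* of $u\in U$ is a generator $s$ with $us^{-1}\in U$. Let $H_{u,s}\subset V$ be the closed half-space of vectors pointing into $\bar u$ across its wall $s$. Let $\rho_{u,s}$ be the reflection in that wall.

A *system* on $U$ is a family of positively homogeneous convex functions $g_u:V\to\mathbb R$, $u\in U$, such that:

- **(A1)** If $s,t$ are descents of $u$, then $uz^{-1}\in U$ for all $z\in W_{\{s,t\}}$.
- **(A2)** If $s$ is a descent of $u$, then $g_{us^{-1}}=g_u$ on $H_{u,s}$.
- **(A3)** If $s$ is a descent of $u$, then $g_u(\eta)\le g_u(\rho_{u,s}\eta)$ for $\eta\in H_{u,s}$.

Define $g(a,\eta)=g_u(\eta)$ on $O(U)$, where $u$ is the source. Let $U^-$ be the set of $u$ for which $g_u$ takes a negative value. We also consider two further conditions:

- **(A4)** For $u\in U\setminus U^-$, only finitely many simple $z$ satisfy $uz^{-1}\in U$.
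- **(A5)** Let $w\le u$ in $U$, with $g_u\ge0$. Suppose $g_u$ vanishes at a vector that lies outside $H_{u,s}$ for every last letter $s$ of $w^{-1}u$. Then $g_w\ge0$.

**Proposition 4.** Suppose a system satisfies (A4), $\operatorname{Sal}(U)$ is contractible, and $U^-\neq\emptyset$. Then $\{g<0\}$ is weakly contractible, and every element of $U$ lies above an element of $U^-$.

*Proof.* **Step 1: reduction to $\operatorname{Sal}(U^-)$.** By (A2) and (A3), $U^-$ is downward closed in $U$. By (A2), the function $g$ on $O_c$ is $g_b$, where $b$ is the top of $c$.

If $b\in U^-$, repeated use of (A3) moves a vector with $g_b<0$ into the closure of $V_c$. Hence the open convex set $V_c\cap\{g_b<0\}$ is nonempty exactly when $b\in U^-$. The nerve lemma gives $\{g<0\}\simeq\operatorname{Sal}(U^-)$.

**Step 2: the greatest simple descent.** For $u\in U\setminus U^-$, order the finite set in (A4) by right divisibility. Suppose $sz$ and $tz$ are distinct elements of this set that cover $z$. By (A1) the set contains $W_{\{s,t\}}z$. So this coset is finite, and its longest element bounds both $sz$ and $tz$.

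By the diamond lemma the set has a greatest element $z_u$. Put $\nu(u)=uz_u^{-1}$. If $v\in U$ and $v^{-1}u$ is simple, then $\nu(u)\le v$ and $\nu(u)^{-1}v$ is simple. If moreover $v\notin U^-$, it follows that $\nu(v)\le\nu(u)$.

Define
$$U^{(0)}=U^-,\qquad U^{(k)}=U^{(k-1)}\cup\{u\in U\setminus U^-:\nu(u)\in U^{(k-1)}\}.$$
These sets are downward closed in $U$, and $v\in U^{(k)}$ implies $vs\in U^{(k+1)}$. Since $\operatorname{Sal}(U)$ is connected, they exhaust $U$. This proves the last assertion.

**Step 3: comparing the stages.** Consider a chain $c_0\subset\dots\subset c_l$ of cells of $\operatorname{Sal}(U^{(k)})$, with tops $b_0\le\dots\le b_l$. If all the tops lie in $U^{(k-1)}$, put $\Gamma=c_l$. Otherwise let $b_j$ be the first that does not, and put
$$\Gamma=\operatorname{Sal}\{v:\nu(b_j)\le v\le b_l\}.$$
By Step 2, $\Gamma$ contains $c_l$, and it shrinks on passing to a subchain. By (T3), both $\Gamma$ and $\Gamma\cap\operatorname{Sal}(U^{(k-1)})$ are contractible.

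The carrier lemma now shows that $\operatorname{Sal}(U^{(k-1)})\to\operatorname{Sal}(U^{(k)})$ is a homotopy equivalence. Hence $\operatorname{Sal}(U^-)\simeq\operatorname{Sal}(U)$. ∎

### 3.3. Morse theory

Let $\mathcal Z$ be the universal cover of $Y$, with $\pi$ the projection to $E_y$. Alternatively, let $\mathcal Z=\widetilde{\mathcal M}$ for an essential affine arrangement, with $\pi$ the projection to $E$.

Form a cell complex $\mathcal K$ with one cell for each pair $(F,\mathcal V)$. Here $F$ is a face of the arrangement in the target, $\operatorname{St}F$ is its open star, and $\mathcal V$ is a component of $\pi^{-1}(\operatorname{St}F)$. The cell is a copy of $F$, and incidence is given by inclusion of the sets $\mathcal V$. The map $\pi$ lifts to a continuous map $q:\mathcal Z\to\mathcal K$. The preimage of the open star of $(F,\mathcal V)$ is $\mathcal V$.

Fix $e\in F$. The hyperplanes lying over $e$ have a complement of the form $\mathcal M$ in §3.1, with $\pi=e+\eta$. The part of our arrangement complement over $\operatorname{St}F$ includes into this $\mathcal M$ by a homotopy equivalence. That inclusion factors through the whole arrangement complement, so the first factor is injective on $\pi_1$. Thus $\mathcal V$ is the part of the corresponding $\widetilde{\mathcal M}$ where $e+\eta\in\operatorname{St}F$.

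Let $\mathcal X\subset\mathcal Z$ be open, and let $h:\mathcal X\to\mathbb R_{\ge0}$. Let $d$ be the point over $e$ in the cell $(F,\mathcal V)$. A *chart* at $d$ is a system $(U,g)$, with $\operatorname{Sal}(U)$ contractible, such that:

- the shear $(a,\eta)\mapsto(a+t\eta,\eta)$, $t\in\mathbb R$, preserves $\mathcal X\cap\mathcal V$ and $h$;
- $O(U)\cap\mathcal V\subset\mathcal X$, and every point of $\mathcal X\cap\mathcal V$ enters $O(U)$ for large $t$;
- $h=h(d)+g$ on $O(U)\cap\mathcal V$, for a constant $h(d)$.

**Proposition 5.** Suppose there is a chart at every $d$ whose open star meets $q(\mathcal X)$.

(a) The image $K=q(\mathcal X)$ is a subcomplex, and $h$ descends to a cellwise affine function on $K$. The map $q:\mathcal X\to K$ is a weak equivalence over every open subset.

(b) Suppose also that the vertex values of $h$ lie in $\frac1N\mathbb Z$ for some $N$, and that the charts with $h(d)>0$ satisfy (A4) and (A5). Then the inclusion of $K_0=\{h=0\}$ in $K$ is a partial equivalence.

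*Proof.* (a) Taking $\eta=0$ shows that each $d$ with a chart belongs to $K$, and that $h$ is constant on its fibre. Thus $K$ is a subcomplex. The function $h$ is affine on every segment issuing from $d$ in its star. Hence it is affine on closed cells.

Open star-shaped neighbourhoods $\Omega$ of points $d$, contained in their open stars, form a basis of $K$. Apply (T1) first to the shear and then to the scaling of $\eta$. Taking preimages in $\mathcal X$, we get
$$q^{-1}\Omega\simeq O(U),\qquad q^{-1}(\Omega\cap\{h<h(d)\})\simeq\{g<0\}.\tag{1}$$
The first equivalence and (T2) prove (a).

(b) Suppose that $h(d)=c>0$ and that $d$ is not a local minimum. Then $U^-\neq\emptyset$. By (1), part (a) and Proposition 4, the set $\Omega\cap\{h<c\}$ is weakly contractible.

We claim that the open star of $d$ contains no local minimum $d'$ of value $c$. Represent such a $d'$ by a vector $\eta$ in a window $u\in U$, and choose $w\le u$ in $U^-$. If $s$ is a last letter of $w^{-1}u$ and $\eta\in H_{u,s}$, then $\eta$ represents the same point $d'$ in the window $us^{-1}$. So we may assume that there is no such letter. By convexity, $g_u\ge g_u(\eta)=0$. Now (A5) contradicts $w\in U^-$.

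It follows that the local minima of value $c$ form an open and closed subset of $\{h\le c\}$. By (T2), the inclusion of $\{h<c\}$ into the rest of $\{h\le c\}$ is a weak equivalence.

Finally, for $c\in\frac1N\mathbb Z_{\geq 0}$, the set $\{h<c+\frac1N\}$ deformation retracts to $\{h\le c\}$ cell by cell, since no vertex has an intermediate value. Induction on $c$ finishes the proof. ∎

## 4. Stability conditions on a Kodaira fibre

Take a relatively minimal projective elliptic surface with a section and a fibre $C$ of affine type $\tilde R^{(1)}$. Let $C_0,\dots,C_l$ be the components of $C$, with $C_0$ of multiplicity one. Let $\mathcal D$ be the bounded derived category of coherent complexes supported on $C$.

The canonical bundle is trivial near $C$, so $\operatorname{Hom}(B,B')^*\cong\operatorname{Hom}(B',B[2])$. Give $B$ the class $(a,m,n)\in\Lambda$, where
$$c_1(B)=a+n[C],\qquad a\in\bigoplus_{i\ne0}\mathbb ZC_i=\mathbb Z\tilde R,\qquad m=n-\chi(B).$$
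The Euler form is the form $\chi$ of §2. For objects in a common heart,
$$\chi(B,B')=\hom(B,B')-\operatorname{ext}^1(B,B')+\hom(B',B).\tag{2}$$

Call a locally finite stability condition $\sigma=(Z,\mathcal P)$ *normalized* if $Z=x_p+iy_{p'}$ for some $p,p'\in\mathfrak h$ and $Z$ vanishes on no root. We write $Z=x+iy$.

By (2), the class of a stable object is a root or lies in the radical $\mathbb Z^2$. Hence the support property holds, locally uniformly in $Z$. By Bridgeland's deformation theorem [B2, Theorem 7.1], as applied in [B3, §8], the normalized stability conditions form a covering of the space $Y$ for $\gamma=1$.

Let $\phi^\pm$ be the extreme phases. We write $G_{>0}$ and $G_{\ge0}$ for Harder–Narasimhan (HN) truncations. The following facts are standard [B2; B3, §9].

**(S1)** The functions $\phi^\pm(G)$ are continuous, locally uniformly in $G$. Stability is open and semistability is closed. Each $\mathcal P(\phi)$ has finite length.

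**(S2)** Fix $G$ and $\sigma$. For $\sigma'$ near $\sigma$, the HN filtration of $G$ for $\sigma'$ refines that for $\sigma$. Each old factor of phase $\phi$ is refined inside $\mathcal P_\sigma(\phi)$.

They have the following consequence.

**(S3)** Along a path on which $y$ stays in one open face, the categories $\mathcal P(<k)$, $\mathcal P(\le k)$, $\mathcal P(>k)$ and $\mathcal P(\ge k)$ are constant for $k\in\mathbb Z$. The same holds for $x$ and $k\in\frac12+\mathbb Z$.

Indeed, if $y$ kills the class of a stable object at one point of the path, it kills that class everywhere on the path. By (S1) and (S2), each condition $\phi^\pm(G)=k$ is then open and closed.

Call $\sigma$ *geometric* if $\mathcal P(0,1]$ is the category $\mathrm{Coh}_C$ of sheaves supported on $C$. Gieseker stability for an ample class gives an example, with $p=p'$. By (S3), the geometric conditions form a connected set, parametrized by arbitrary $x$ and by $y$ in the fundamental alcove. Let $\mathrm{Stab}^\circ$ be the component containing them.

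Define the rotated condition
$$\sigma^\sharp=(-iZ,\ \mathcal P(\,\cdot+\tfrac12)),\qquad (x^\sharp,y^\sharp)=(y,-x).$$
Up to complex conjugation, this is Ion's exchange of real and imaginary parts.

**Lemma 6.** Let $\sigma\in\mathrm{Stab}^\circ$.

**(G1)** If $y$ lies in an alcove, then $\mathcal P(0,1]=\Phi(\mathrm{Coh}_C)$ for an autoequivalence $\Phi$. The functions $y(\Phi\mathcal O_{C_i})$ are the simple affine roots of that alcove.

**(G2)** Suppose $y$ lies on exactly one mirror, and $v$ is a root with $y(v)=0$ and $0<x(v)<1$. Then $\mathcal P(0)$ contains an object of class $v$.

Both statements also hold for $\sigma^\sharp$.

*Proof.* We follow [B3, §§10–12]. Suppose first that all point sheaves $\mathcal O_p$, $p\in C$, are stable of phase $1$. By the argument of [B3, Lemma 10.1], any other stable object with phase in $(0,1]$ has cohomology only in degrees $-1$ and $0$, with $H^{-1}$ torsion-free. Support on $C$ forces $H^{-1}=0$. Hence $\mathcal P(0,1]=\mathrm{Coh}_C$.

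Now take a boundary point of the geometric set at which $y$ lies only on the mirror of $C_i$. Choose $k$ with $-1<x(\mathcal O_{C_i}(k))<0$. The objects
$$S=\mathcal O_{C_i}(k),\qquad S'=\mathcal O_{C_i}(k-1)[1]$$
are semistable of phase $1$ by continuity. They are stable because their classes cannot be decomposed in $\mathcal P(1)$. The objects $S[-1]$ and $S'[-1]$ prove (G2) at this point.

Let $\mathrm{Tw}$ be the spherical twist in $S$. For $p\notin C_i$, the object $\mathrm{Tw}\,\mathcal O_p=\mathcal O_p$ remains stable, since its only possible proper factors are $S$ and $S'$. For $p\in C_i$, the defining triangle of the twist gives a nonsplit extension
$$0\to S'\to\mathrm{Tw}\,\mathcal O_p\to S\to0$$
in $\mathcal P(1)$. This object is stable just across the wall, where $S'$ has the smaller phase.

By (S3), all the $\mathrm{Tw}\,\mathcal O_p$ are stable throughout the adjacent chamber. That chamber is therefore the image of the geometric set under $\mathrm{Tw}$. Since $\mathrm{Tw}$ acts on $\Lambda$ by a reflection, crossing walls along a generic path proves (G1) and (G2) in general.

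For $\sigma^\sharp$, use the relative Fourier–Mukai autoequivalence $\Psi$ that takes points to stable fibre sheaves with $c_1=[C]$ and Euler characteristic $1$ [B1; BM, §4]. These sheaves are stable with $Z=i$ for a Gieseker condition $\sigma_1$. So all points are stable of phase $1$, with central charge $-1$, for $(\Psi[1])^{-1}\sigma_1^\sharp$.

The functor $\Psi$ acts on $\Lambda$ by an isometry. Hence an integral shear $Z\mapsto Z+j\operatorname{Im}Z$ makes this last condition normalized, and it is then geometric. By connectedness, the same operation takes $\sigma^\sharp$ into $\mathrm{Stab}^\circ$ for every $\sigma\in\mathrm{Stab}^\circ$. The shear affects neither (G1) nor (G2). ∎

Return to general $\gamma$, and let $X$ be the universal cover of $Y$. Lift the inclusion of $Y$ in the ADE complement to a map $X\to\mathrm{Stab}^\circ$. Fix a nonzero object $G$, and put
$$X_b=\{\sigma\in X:\phi^+_\sigma(G)<b\}.$$

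## 5. Convex functions near a face

Fix a face $F\subset E_y$, a point $y_0\in F$, and a component $\mathcal V\subset X$ over $\operatorname{St}F$. We use §3.1 for the affine arrangement in (F2), with coordinates $(a,\eta)=(x,y-y_0)$.

Let $\mathcal P_u$ be the slicing at a point $(x,y_0)$ of the window $u$. By (S3), the categories
$$\mathcal H_u=\mathcal P_u[0,1),\qquad \mathcal A_u=\mathcal P_u(0)$$
do not depend on $x$. The second is the Serre subcategory of the heart $\mathcal H_u$ on which $y_0$ vanishes. Every $x\in\bar u$ is positive on its nonzero objects.

**Lemma 7.** The simple objects of $\mathcal A_u$ consist of one rigid object for each simple root of $R_0$, together with objects whose classes lie in the radical.

*Proof.* Let $v$ be a simple root. Inside $\mathrm{Stab}^\circ$, move $y$ slightly to a generic point of the mirror of $v$. By (G2), (S3) and (S1), there is an object of class $v$ in $\mathcal A_u$. It is simple because $v$ is a simple root, and it is rigid by (2).

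By (2), nonisomorphic simple objects have $\chi=-\operatorname{ext}^1\le0$. Every positive root pairs positively with some simple root. So there are no other simple objects whose classes are roots. ∎

Let $\mathcal S_{u,s}$ be the set of simple objects belonging to the wall $s$ of $\bar u$. By (F2) and (2), there are no extensions among them. For $S\in\mathcal S_{u,s}$, we have $H_{u,s}=\{\eta:\eta(S)\ge0\}$.

**Lemma 8.** Let $\sigma=(x,y_0+\eta)$ lie in the window $u$, and let $N\in\mathcal P_\sigma(<1)$. Then $N\in\mathcal P_u(<1)$ if and only if $x(B)\ge0$ for every subobject $B\subset N_{>0}$ in $\mathcal P_\sigma(0,1]$ with $y_0(B)=0$.

*Proof.* Replace $\eta$ by $\varepsilon\eta$ and let $\varepsilon\to0$. The heart stays constant for $\varepsilon>0$, and $\phi^+(N)\le1$ in the limit.

A subobject with $y_0(B)=0$ and $x(B)<0$ has phase tending to $1$, which forces equality. Conversely, if equality holds, the limiting top HN factor is such a subobject by (S2). ∎

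Each nonzero $B$ in Lemma 8 has $\eta(B)>0$, since its phases lie in $(0,1)$.

**Lemma 9.** Let $z$ be simple. Then $\mathcal H_{uz}=\langle\mathcal F[1],\mathcal T\rangle$ is the tilt of $\mathcal H_u$ at a torsion pair $(\mathcal T,\mathcal F)$ with $\mathcal F\subset\mathcal A_u$. Every point of the chamber $\overline{uz}$ is negative on the nonzero objects of $\mathcal F$, and positive on those of $\mathcal T\cap\mathcal A_u$.

*Proof.* Choose generic $x\in\bar u$ and $x'\in\overline{uz}$. Let $\eta$ be a small positive multiple of $x'-x$. The segment from $(x,y_0+\eta)$ to $(x',y_0+\eta)$ joins the two windows, and (S3) applies along it.

Lemma 8 gives $\mathcal P_u(<1)\subset\mathcal P_{uz}(<1)$. Continuity gives $\mathcal P_u(>0)\subset\mathcal P_{uz}(\ge0)$. Hence
$$\mathcal P_u(>0)\subset\mathcal P_{uz}(\ge0)\subset\mathcal P_u(\ge0).$$
This describes a tilt with $\mathcal F\subset\mathcal A_u$. The signs follow because $\mathcal F[1]$ and $\mathcal T\cap\mathcal A_u$ lie in $\mathcal A_{uz}$. ∎

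Such a tilt changes cohomology objects only by objects killed by $y_0$. Therefore:

$$\text{the value of $y_0$ on each $\mathcal H_u$-cohomology object of $G$ is independent of $u\in A$.}\tag{3}$$

Put $U=\{u:G\in\mathcal P_u(<1)\}$, which is an upper set. For $u\in U$, let $M_u=G_{\ge0}\in\mathcal H_u$ and
$$\mathcal Q_u=\{Q\subset M_u:\ M_u/Q\in\mathcal A_u\}.$$
These subobjects contain $G_{>0}$, and $M_u/G_{>0}$ has finite length. So they have finitely many classes. Define
$$f_u(\xi)=\max_{Q\in\mathcal Q_u}\xi(Q)\quad(\xi\in E_x),\qquad g_u(\eta)=\max_{Q\in\mathcal Q_u}\eta(Q)\quad(\eta\in V).$$

**Lemma 10.** Let $u\in U$.

(a) If $z$ is simple and $\xi$ lies in the closure of $\overline{uz}$, then $f_u(\xi)=\xi(M_{uz})$.

(b) Let $s$ be a descent of $u$, and suppose $\xi\ge0$ on $\mathcal S_{u,s}$. Then $f_{us^{-1}}(\xi)=f_u(\xi)\le f_u(\rho_{u,s}\xi)$.

(c) The functions $g_u$ form a system on $U$.

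(d) At a point $(x,y_0+\eta)$ of the window $u$, we have $y(G_{>0})=y_0(M_u)+g_u(\eta)$.

*Proof.* (a) The object $M_{uz}$ is the torsion part of $M_u$ in Lemma 9. For $Q\in\mathcal Q_u$, the quotient $M_{uz}/(Q\cap M_{uz})$ lies in $\mathcal T\cap\mathcal A_u$, and $Q/(Q\cap M_{uz})$ lies in $\mathcal F$. Hence $\xi(Q)\le\xi(M_{uz})$.

(b) The equality follows from (a). For $S\in\mathcal S_{u,s}$, Lemma 9 gives $S\in\mathcal P_{us^{-1}}(1)$. Since $s$ is a descent,
$$\operatorname{Hom}(S,M_u)=\operatorname{Hom}(S,G)=0.\tag{4}$$
For $Q\in\mathcal Q_u$, form the exact sequence
$$0\to Q^\circ\to Q\to\bigoplus_{S\in\mathcal S_{u,s}}S^{b_S}\to0,\qquad b_S=\hom(Q,S).$$
Then $Q^\circ\in\mathcal Q_u$, and $\operatorname{Hom}(Q^\circ,S)=\operatorname{Hom}(S,Q^\circ)=0$. By (4) and (2),
$$b_S\le\operatorname{ext}^1(S,Q^\circ)=-\chi(S,Q^\circ).$$
Thus
$$\xi(Q)\le\xi(Q^\circ)-\sum_S\xi(S)\chi(S,Q^\circ)=(\rho_{u,s}\xi)(Q^\circ).$$

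(c) Since $g_u(\eta)=\lim_{t\to\infty}f_u(\xi+t\eta)/t$, part (b) gives (A2) and (A3).

For (A1), apply Lemma 9 to $uz^{-1}$ and $u$. It shows that $uz^{-1}\in U$ exactly when $\operatorname{Hom}(\mathcal F[1],G)=0$. By (4), it suffices to show that each $B\in\mathcal F[1]$ has all its composition factors in $\mathcal S_{u,s}\cup\mathcal S_{u,t}$.

If $W_{\{s,t\}}$ is finite, take a point in the common face of type $\{s,t\}$ of the two chambers. It is both nonnegative and nonpositive on $B$, so it kills every composition factor of $B$.

If $W_{\{s,t\}}$ is infinite, the two families form a union of components of the Dynkin diagram of $R_0$. They therefore have no extensions with other simple objects. Every simple quotient of $B$ lies in $\mathcal F[1]$, so its wall separates the two chambers, and it belongs to one of the two families. The claim follows.

(d) For small $\eta$, (S2) shows that $G_{>0}$ belongs to $\mathcal Q_u$. It maximizes $y$ there, because the positive-phase HN part of the old phase-zero factor maximizes the imaginary part among its subobjects. For other $\eta$, both sides are affine along rays by (S3). ∎

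The next lemma excludes spurious minima. It will give (A5) in both applications of Proposition 5.

**Lemma 11.** Let $w\le u$ in $U$. Suppose $f_u$ attains its minimum $\mu$ at a point $\xi$ that is negative on $\mathcal S_{u,s}$ for every last letter $s$ of $w^{-1}u$. Then $\min f_w=\mu$.

*Proof.* We use King's notion of stability. For $\zeta\in E_x$, call $B\in\mathcal A_u$ *$\zeta$-semistable* if $\zeta(B)=0$ and $\zeta\ge0$ on all quotients of $B$. The simple objects of the resulting abelian category are called *$\zeta$-stable*.

**Step 1: the $\zeta$-stable objects.** Let $u^\zeta=uz$, where $z$ is simple and $\overline{uz}$ contains $\zeta+\varepsilon(x-\zeta)$ for $x\in\bar u$ and small $\varepsilon>0$. In Lemma 9, $\zeta$ is then negative on the nonzero objects of $\mathcal F$ and nonnegative on $\mathcal A_{uz}$.

A $\zeta$-semistable object has no nonzero quotient in $\mathcal F$, so it lies in $\mathcal A_{uz}$. Conversely, an object of $\mathcal A_{uz}$ killed by $\zeta$ has no nonzero subobject in $\mathcal F[1]$. It therefore lies in $\mathcal T$ and is $\zeta$-semistable.

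Thus the $\zeta$-stable objects are the members of the families $\mathcal S_{uz,t}$ whose walls contain $\zeta$. These walls have independent normals.

**Step 2: descent.** We induct on the length of $w^{-1}u$, the case $u=w$ being trivial. Let $\Sigma$ be the convex set on which $f_u=\mu$. We may take $\xi$ in its relative interior.

Let $s$ be a last letter. By Lemma 10(b), $\rho_{u,s}\xi\in\Sigma$. So we can choose $\zeta$ in the relative interior of $\Sigma$ that is positive on $\mathcal S_{u,s}$ and lies only on walls containing $\Sigma$.

Starting from $u$, remove last letters whose simple objects are $\zeta$-positive, for as long as possible. This gives $u_1$ with $w\le u_1<u$ and $f_{u_1}=f_u$ near $\zeta$. By convexity, $\zeta$ minimizes $f_{u_1}$, with value $\mu$. If $\zeta$ is negative for every last letter of $w^{-1}u_1$, the induction hypothesis finishes the proof.

Otherwise some last letter $t$ has a wall $H$ containing $\zeta$, and hence containing $\Sigma$. We show that this is impossible.

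**Step 3: the contradiction.** All points in the relative interior of $\Sigma$ have the same maximizers in $\mathcal Q_u$. These maximizers are closed under sum and intersection. Choose a maximal chain of them, with least term $Q_0$ and successive quotients $B_i$. Each $B_i$ is both $\xi$-stable and $\zeta$-stable.

Let $L$ be the intersection of the walls of the $B_i$, so that $\Sigma\subset L$. On $L$ near $\zeta$, the function $f_u$ is evaluation on $Q_0$. It is affine there and has a minimum at $\zeta$, so it is constant. Hence $L$ is the affine span of $\Sigma$.

Every wall crossed from $u_1$ to $u$ is crossed toward $\zeta$ and does not contain $\zeta$. Therefore $u_1^\zeta=u^\zeta$, and $\mathcal S_{u_1,t}$ is one of the families in Step 1. Since $L\subset H$ and the walls of those families are independent, some $B=B_i$ belongs to $\mathcal S_{u_1,t}$.

Put $u_2=u_1t^{-1}$. The gallery from $u_2$ to $u$ crosses no wall twice, so $u_2^{-1}u$ is simple. For this pair, $B$ lies in the torsion class $\mathcal F[1]$ of $\mathcal H_u$. So does any simple quotient $S'$ of $B$.

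The wall of $S'$ therefore separates $\bar u_2$ from $\bar u$. Its type is a last letter of $u_2^{-1}u$, and hence of $w^{-1}u$. By hypothesis $\xi(S')<0$. This contradicts the $\xi$-stability of $B$. ∎

## 6. Morse theory in the real part

We keep the notation of §5.

**Proposition 12.** If $U$ is nonempty, then $\operatorname{Sal}(U)$ is contractible.

*Proof.* Put $U_k=\{u:G\in\mathcal P_u(<k+1)\}$. These upper sets exhaust $A$, and $U_0=U$. Since $\widetilde{\mathcal M}$ is contractible, it suffices to prove that $O(U_{k-1})\to O(U_k)$ is a partial equivalence for each $k\ge1$.

Apply §5 to $G[-k]$. By (3) and the assumption $U_0\ne\emptyset$, the resulting objects $M_u$, $u\in U_k$, lie in $\mathcal A_u$. The directions parallel to all walls kill these objects, so we may split those directions off.

We use §3.3 with $\mathcal X=O(U_k)$, $\pi=x$, and $h=x(M_u)$, where $u$ is the source. This function is nonnegative, and its vertex values have a common denominator.

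**Charts.** Let $d$ lie over a point $e$ of a face of type $T$. The windows that meet the corresponding component $\mathcal V$ form a coset $bA_T$. The local model is the finite arrangement of type $T$, with coordinates
$$(a',\eta')=(-\eta,\ x-e).$$
Its windows are also indexed by $bA_T$: the local window $u$ is the one containing $O_{(u,T)}$. Put $U'=U_k\cap bA_T$, and let $g'_u$ be the directional derivative of $f_u$ at $e$.

By Lemma 10 this is a system. By (T4), $\operatorname{Sal}(U')$ is contractible. In particular it is connected, so $f_u(e)$ is independent of $u\in U'$.

A point of the local window $u$ has original source $uz$ for some $z\in W_T$, and $x$ lies in the closure of $\overline{uz}$. If $u\in U'$, the point therefore lies in $\mathcal X$, and Lemma 10(a) gives
$$h=f_u(x)=f_u(e)+g'_u(x-e).$$
The local shear fixes $x$ and the original source $v$. For large time it carries the point into the local window $v$. Thus $(U',g')$ is a chart.

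Condition (A4) holds because $W_T$ is finite. Condition (A5) is Lemma 11, applied at $e+\varepsilon\eta'$. Proposition 5 now shows that $K_0\to K$ is a partial equivalence.

**The zero set.** If $h(d)=0$ and $u\in U'$, all composition factors of $M_u$ belong to walls of type $T$. Then $f_u$ vanishes on the chamber of $u\Delta_T$. By Lemma 10(a), $M_{u\Delta_T}=0$, that is, $u\Delta_T\in U_{k-1}$. Conversely, $h$ vanishes on $O(U_{k-1})$. Hence $K_0=q(O(U_{k-1}))$.

The same charts, with zero functions, apply to $O(U_{k-1})$. So $O(U_{k-1})\to K_0$ is a weak equivalence by Proposition 5(a), which finishes the proof. ∎

## 7. Morse theory in the imaginary part

Now use §3.3 with $\mathcal X=X_1$, $\pi=y$, and $h(\sigma)=y(G_{>0})$.

**Proposition 13.** These data satisfy all the hypotheses of Proposition 5, with the systems $(U,g)$ of §5 as charts.

*Proof.* **Charts.** By (S3), the shear preserves $X_1$ and $h$. By openness and (S3), the windows in $U$ lie in $X_1$. Shearing gives $O(U)\cap\mathcal V\subset X_1$.

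Fix a point of $X_1\cap\mathcal V$. The subobjects $B$ in Lemma 8 have phases at most $\phi^+(G)<1$. So $x(B)\ge-c\,\eta(B)$ for a constant $c$. When $t>c$ and $x+t\eta$ is off the walls, Lemma 8 places the sheared point in $O(U)$.

Thus $U$ is nonempty, and $\operatorname{Sal}(U)$ is contractible by Proposition 12. Lemma 10(d) and (3) give $h=h(d)+g$. The vertex values of $h$ have a common denominator, because the vertices of $E_y$ do.

**Condition (A4).** Suppose $h(d)>0$ and $g_u\ge0$. The window $u$ meets finitely many chambers $\kappa$ of $K$, one over each chamber adjacent to $F$. On the closure of each, $h\ge h(d)>0$.

On $\kappa$, use (G1) to write $G_{>0}=\Phi(N)$ for a sheaf $N$. Then
$$h=\sum_i n_i\,y(\Phi\mathcal O_{C_i}),$$
where $n_i$ is the generic length of $N$ along $C_i$.

Take a wall of $\kappa$ containing $F$, and evaluate $h$ at the opposite vertex. By (F1), some $C_i$ belonging to that wall has $n_i>0$. So $\mathcal O_{C_i}(j)$ embeds in $N$ for $j\ll0$. Fix such a subobject $B=\Phi\mathcal O_{C_i}(j)$ for each of these walls. It satisfies $y_0(B)=0$.

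Fix $x\in\bar u$. Suppose that $v=uz^{-1}\in U$ with $z$ simple. Choose a generic $x'\in\bar v$ and put $\eta=x-x'$. At imaginary part $y_0+\varepsilon\eta$, the segment from $x'$ to $x$ joins the windows $v$ and $u$ over one chamber $\kappa$. Lemma 8 gives $x'(B)\ge0$ for the objects $B$ chosen for $\kappa$. That is,
$$0<\eta(B)\le x(B).$$
These inequalities bound $\eta$ modulo the direction of $F$, which is parallel to all the walls in $E_x$. Hence only finitely many $z$ occur.

**Condition (A5).** Suppose $g_u\ge0$, and let $\eta$ be a zero of $g_u$ as in (A5). The function $f_u$ is a maximum of finitely many affine functions, and its recession function is $g_u$. It therefore attains a minimum, say at $\xi$.

Every $\xi+t\eta$ with $t\ge0$ is also a minimum. For large $t$, Lemma 11 applies and shows that $f_w$ is bounded below. Hence $g_w\ge0$. ∎

**Proposition 14.** There is an open set $X'$ with $\{\phi^+(G)\le0\}\subset X'\subset X_{1/2}$ such that $X'\to X_1$ is a partial equivalence.

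*Proof.* Let $(F,\mathcal V)$ be a cell of $K_0$. We first show that
$$X_{1/2}\cap\mathcal V=O(U)\cap\mathcal V.\tag{5}$$
For $u\in U$ we have $y_0(M_u)=0$, so $G\in\mathcal P_u(\le0)$. Within a window, move $y$ to $y_0$ while keeping $x$ fixed. By (S3) for the real part, a point of the window $u$ lies in $X_{1/2}$ exactly when $u\in U$. Since $X_{1/2}$ is open, the left side of (5) is contained in the right.

A point of the right side has $\phi^+(G)\le\frac12$ by continuity. Suppose equality holds, with top HN factor $B$. Scaling $\eta$ does not change $B$, and $0<y(B)\le h$, where $h\to0$. So $y_0(B)=0$ and $\eta(B)>0$.

At $(x-\varepsilon\eta,y)$, the real part of $Z(B)$ is then negative. By (S2), $\phi^+(G)>\frac12$ there. This contradicts the fact that the source lies in $U$, and proves (5).

Let $\mathcal N\subset K$ be the union of the open stars of the cells of $K_0$. The zero set of $h$ on a closed simplex is empty or a single face. So these stars form a basis-like cover of $\mathcal N$, and $\mathcal N$ deformation retracts to $K_0$.

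Put $X'=X_{1/2}\cap q^{-1}\mathcal N$. By (5), (T1) and (T2), the inclusion $X'\to X_1\cap q^{-1}\mathcal N$ is a weak equivalence. Propositions 5 and 13 finish the proof. ∎

## 8. The exchange, and the proofs of the theorems

Sections 5–7 use only the Euler form and properties (F1), (F2), (S1)–(S3), (G1) and (G2). All of these hold for the rotated family $\sigma^\sharp$. So Proposition 14 applies to every shift of $G$, both before and after exchanging the real and imaginary parts. This gives the following.

**Corollary 15.** Let $b\in\frac12\mathbb Z$ and $k\ge1$. Every map $[0,1]^k\to X_{b+1}$ that takes the boundary into $\{\phi^+(G)\le b\}$ is homotopic, relative to the boundary, to a map into $X_{b+1/2}$.

**Proof of Theorem 1.** Choose a vertex $y_0$ of $E_y$, a component $\mathcal V$, a window $w$, and a point $\sigma_0=(x,y_0)$ in that window. Take
$$G=\bigoplus_s\ \bigoplus_{S\in\mathcal S_{w,s}}S.$$
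Then $\phi^+_{\sigma_0}(G)=0$. By (4), $w$ has no descent in $U$.

We claim that $U=wA^+$. Since $\operatorname{Sal}(U)$ is connected, it suffices to show that $wA^+$ is closed under descents. We induct on the length of $w^{-1}u$. Let $s$ be a last letter of this element, and let $t\ne s$ be a descent of $u$.

By (A1), all $uz^{-1}$ with $z\in W_{\{s,t\}}$ lie in $U$. Those for which $z$ ends in $s$ lie in $wA^+$ by induction. So $W_{\{s,t\}}$ is finite, and
$$ut^{-1}\ge u\Delta_{\{s,t\}}^{-1}\ge w.$$
This proves the claim.

The chamber $\bar w$ is bounded, since $y_0$ is a vertex. Hence
$$g_w(\eta)=\sum_S\max(\eta(S),0)>0\qquad\text{for }\eta\ne0.$$
By (A2) and (A3), the minimum of $g_u$ on the unit sphere does not decrease when $u$ is replaced by $us$. So every $g_u$ with $u\in U$ is positive away from zero.

It follows that $d=q(\sigma_0)$ is an isolated point of $K_0$. By Propositions 5 and 13, the component of $X_1$ containing $\sigma_0$ is weakly contractible.

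Any sphere in $X$ based at $\sigma_0$ lies in some $X_b$, by compactness. Repeated use of Corollary 15 moves it into that component of $X_1$, keeping the base point fixed. So all homotopy groups of $X$ vanish, and $Y$ is aspherical. ∎

**Proof of Theorem 3.** Take $\gamma=1$, so that $X\to\mathrm{Stab}^\circ$ is a covering. Keep $\sigma_0$, $w$, $G$ and $d$ as above. Suppose $\sigma_0'\in X$ has the same image as $\sigma_0$.

By Corollary 15, a path from $\sigma_0$ to $\sigma_0'$ can be moved into $X_1$. The points $q(\sigma_0')$ and $d$ both lie in $K_0$. Since $K_0\to K$ is injective on components and $d$ is isolated in $K_0$, they are equal.

Thus $\sigma_0'$ lies in a window $u\in wA^+$. Its simple objects are the summands of $G$, so $u$ has no descent by (4). Hence $u=w$ and $\sigma_0'=\sigma_0$. The covering has one sheet, and $\mathrm{Stab}^\circ\cong X$ is contractible. ∎
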